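\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}

\title{The exact Hausdorff measure of the spectrum of the Thue--Morse Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu and Lv (2026) showed that the spectrum $\Sigma$ of the Thue--Morse
Hamiltonian has Hausdorff dimension one. We determine its exact Hausdorff
measure. For every coupling $\lambda\ne0$ and
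\[
h(r)=r\sqrt{\log(1/r)\,\log\log\log(1/r)},
\]
each nonempty relatively open subset of $\Sigma$ has positive and finite
$\cH^h$-measure, and this measure is given by an explicit formula in the
trace polynomials. Moreover, the $r$-neighborhood of $\Sigma$ has Lebesgue
measure asymptotic to $2\cH^h(\Sigma)/\sqrt{\pi\log(1/r)}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and Main Results}

An aperiodic potential generated by a primitive substitution gives a
Schr\"odinger operator whose spectrum is a Lebesgue null set
\cite{BG93,LTWW02,Lenz02}. The size of this set depends strongly on the
substitution. For the Fibonacci Hamiltonian its Hausdorff dimension lies
strictly between $0$ and $1$ \cite{DGY16}, and tends to $0$ at large
coupling \cite{DEGT08}.

The Thue--Morse spectrum is much larger. Its study goes back to Axel and
Peyri\`ere \cite{AP89} and Bellissard \cite{B90}. Liu and Qu \cite{LQ15}
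bounded its dimension from below by a positive constant independent of
the coupling, and bounds of the same kind followed for the
period-doubling and generalized Thue--Morse models \cite{LQY22,LT23}.
Recently Liu and Lv \cite{LL26} proved that the dimension equals $1$ for
every coupling. The spectrum is therefore a null set of full dimension,
and no power of $r$ measures its size. In this paper we find the gauge
that does, and we compute the corresponding measure.

Let $\tau(a)=ab$, $\tau(b)=ba$, and let
$w_{\rm tm}=\lim_k\tau^{2k}(a)\cdot\tau^{2k}(a)$ be the two-sided
Thue--Morse sequence. Fix a real $\lambda\neq0$, and let $V(n)$ be
$\lambda$ or $-\lambda$ according as $w_{\rm tm}(n)$ is $a$ or $b$. We
write $\Sigma$ for the spectrum of
\[
(H_{{\rm tm},\lambda}\phi)(n)=\phi(n+1)+\phi(n-1)+V(n)\phi(n)
\quad\text{on }\ell^2(\mathbb Z).
\]
The trace polynomials are $x_1(z)=z^2-\lambda^2-2$,
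$x_2(z)=(z^2-\lambda^2)^2-4z^2+2$ and
\begin{equation}\label{trace}
x_{n+2}=x_n^2(x_{n+1}-2)+2,\qquad n\ge1 .
\end{equation}
Put $\sigma_n=\{E\in\R:|x_n(E)|\le2\}$. We use two known facts.

\begin{itemize}
\item[(F1)] The polynomial $x_n$ is the discriminant of an operator of
period $2^n$. Hence $x_n-c$ has only real zeros for $c\in[-2,2]$, and
$\sigma_n$ is a union of $2^n$ \emph{bands of level $n$} with disjoint
interiors, each mapped monotonically onto $[-2,2]$. Each band has length
at most $2\pi2^{-n}$ (see \cite{DS83}).
\item[(F2)] The sets $\sigma_n\cup\sigma_{n+1}$ decrease to $\Sigma$
(see \cite{LQ15}).
\end{itemize}

Let $\HH$ be the upper half-plane, and let
$\gamma(\zeta)=\log|\zeta+\sqrt{\zeta^2-1}|\ge0$ be the Green function of
$\C\setminus[-1,1]$. Define
\begin{equation}\label{Delta}
\Delta(z)=\frac{x_1(z)}{2\lambda}\prod_{j\ge1}
\frac{x_{2j+1}(z)}{x_{2j+1}(z)-2},\qquad u(z)=\gamma(\Delta(z)),
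\end{equation}
and
\[
\Omega=\{E\in\R: x_2(E)<2\}
=\bigl\{E:\sqrt{1+\lambda^2}-1<|E|<\sqrt{1+\lambda^2}+1\bigr\}.
\]
We shall see that $\Sigma\subset\overline\Omega$ and that $u$ is positive
and harmonic in $\HH$. So the vague limit
\begin{equation}\label{mu}
d\mu(E)=\lim_{y\to0^+}\frac1\pi\,u(E+iy)\,dE\quad\text{on }\Omega
\end{equation}
exists and is a finite measure. For small $r>0$ put
\[
h(r)=r\sqrt{\log(1/r)\,\log\log\log(1/r)},
\]
and let $\cH^h$ be the Hausdorff measure defined by the sums
$\sum h(\operatorname{diam}U_i)$.

\begin{thm}\label{thm:main}
Let $\lambda\ne0$. For every open set $U\subset\R$ that meets $\Sigma$,
\[
0<\cH^h(\Sigma\cap U)<\infty .
\]
More precisely, $\operatorname{supp}\mu=\Sigma$, and for every Borel set
$S\subset\R$,
\[
\cH^h(\Sigma\cap S)=\sqrt{2\log2}\;\mu(S).
\]
\end{thm}

The same quantity governs the Minkowski content of the spectrum and the
length of its periodic approximations. Write $|\cdot|$ for Lebesgue
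measure and $\Sigma_r=\{E\in\R:\dist(E,\Sigma)\le r\}$.

\begin{thm}\label{thm:mink}
Let $\lambda\neq0$. Then
\[
\lim_{r\to0}\sqrt{\log(1/r)}\;|\Sigma_r|=\frac{2}{\sqrt\pi}\,\cH^h(\Sigma),
\qquad
\lim_{n\to\infty}\sqrt n\;|\sigma_n\cup\sigma_{n+1}|
=\frac{2}{\sqrt{\pi\log2}}\,\cH^h(\Sigma).
\]
\end{thm}

\noindent\textbf{Remark.}
Theorem~\ref{thm:main} contains the theorem of \cite{LL26}, and shows
that the dimension is $1$ near every point of $\Sigma$. It also gives
upper bounds. For instance, the Hausdorff measure of $\Sigma$ in the
gauge $r\log^\alpha(1/r)$ is zero for $\alpha\le1/2$ and infinite for
$\alpha>1/2$.

\subsection{Sketch of the main ideas}

Let $v_n=x_n^2-2-x_{n+1}$ be the deviation from the Chebyshev recursion.
Liu and Lv observed that $v_{n+1}=(2-x_{n+1})v_n$, so that $\log v_n$
behaves like a centered Birkhoff sum over the doubling map as long as
$v_n$ is small. This suggests that $\Sigma$ is the set of energies at
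which a random walk is never absorbed. There are two obstacles to a
sharp result. The errors of the approximation accumulate, and the
approximation fails when $v_n$ is not small. Indeed, $\Sigma$ contains a
dense set of energies with unbounded trace orbits \cite{LQY17}.

We replace the approximate walk by an exact martingale. Off the
spectrum, $x_n^2/v_n$ converges to $\Delta^2$ along odd $n$. The
interlacing of the zeros of the trace polynomials forces $\Delta$ to
omit $[-1,1]$ in $\HH$, which produces $u$ and $\mu$. The densities
$\pi\mu(D)/|D|$ on dyadic intervals $D$ form a nonnegative martingale,
absorbed at $0$ exactly when $D$ falls into a gap.

Since this martingale is exact, compactness arguments give all the local
information we need. Where it is bounded, the spectrum has a gap of
comparable size, so absorption has a definite probability. Where it is
large, the rescaled trace polynomials are close to cosines, and the
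variance per generation is close to $\pi^2/4$. Under $\mu$ the martingale
then follows a three-dimensional Bessel process. The law of the iterated
logarithm for this process yields the gauge and the constant in
Theorem~\ref{thm:main}. The probability of surviving $n$ generations,
which is of order $n^{-1/2}$, yields Theorem~\ref{thm:mink}.

\subsection{Some remarks}

The closest earlier work is \cite{LL26}. We take from it the recursion
for the deviation ($v_n$ is $-y_{n+1}$ there) and the role of the
observable $\log|2\sin|$. The Fourier coefficients in the proof of
Proposition~\ref{deep} also appear there. We do not use its main theorem
or the central limit theorem on which that theorem rests. The convergence
of rescaled trace polynomials to cosines was discovered, near the zeros
of the $x_n$, in \cite{LQ15}.

The gauge $h$ is the one found by Makarov \cite{M90} for smooth (Zygmund)
measures, and the model for $\mu$ is Kahane's singular measure built from
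an absorbed random walk \cite{K69}. We cannot simply quote these results.
We control the increments of our martingale only in the mean, and we need
an upper bound for the whole support of $\mu$. The treatment of the
points of low density follows a scheme of Taylor and Wendel \cite{TW66}.

The measure $\mu$ is defined by \eqref{mu} and not as a spectral measure.
We make no claim about the dimension of the density of states, or about
other substitutions.

\subsection{Structure of the paper}
Sect.~2 constructs $u$ and $\mu$. Sect.~3 treats the intervals over which
$u$ is bounded, and Sect.~4 those over which it is large. In Sect.~5 we
embed the dyadic martingale in a Brownian motion. Both theorems are
proved in Sect.~6.

Positive constants $c,C$ may depend on $\lambda$ and change from line to
line. Dependence on the block length $K$ is always displayed. For a
positive harmonic function $g$ on $\HH$ we use Harnack's inequality, the
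bound $y|\nabla g(t+iy)|\le g(t+iy)$, and the fact that $g(t+iy)/y$ is
nonincreasing in $y$.

\section{From trace polynomials to a harmonic function}

Put $w_n=2-x_n$ and $v_n=x_n^2-2-x_{n+1}$. By \eqref{trace}, for $n\ge1$,
\begin{equation}\label{wv}
w_{n+2}=x_n^2w_{n+1},\qquad v_{n+1}=w_{n+1}v_n,\qquad v_1=4\lambda^2 .
\end{equation}
Thus $v_n=4\lambda^2w_2\cdots w_n$ has only real zeros. On $\Omega$ we
have $v_n\ge0$ for $n\geq1$ and $x_n\le2$ for $n\ge2$. If $x_n(E)=2$ for
some $n\ge2$, then $x_m(E)=2$ for all $m\ge n$, and $E\in\Sigma$ by (F2).
This applies in particular to the four points of $\partial\Omega$.

Let $Z_n$ be the zero set of $x_n$, and let
$W_n=\{0\}\cup Z_1\cup\dots\cup Z_{n-1}$. The next lemma is essentially
known \cite{AP89,B90,LQ15}.

\begin{lemm}\label{zeros}
{\rm(i)} $Z_n\subset\Omega\cap\Sigma$. On $Z_n$ we have $x_{n+1}\le-2$
and $x_m=2$ for $m\ge n+2$. On $W_n$ we have $x_{n+1}\ge2$.

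{\rm(ii)} $W_n$ has $2^n-1$ points, and each component of
$\R\setminus W_n$ contains exactly one point of $Z_n$.

{\rm(iii)} $\bigcup_nZ_n$ is dense in $\Sigma$. In particular
$\Sigma\subset\overline\Omega$.
\end{lemm}

\begin{proof}
(i) On $Z_1$ we have $x_2=-2-4\lambda^2$. On $Z_n$ with $n\geq2$ we have
$w_n=2$, which forces $w_2>0$ by \eqref{wv}. So $Z_n\subset\Omega$, and
$x_{n+1}=-2-v_n\le-2$ there. Also $w_{n+2}=0$ on $Z_n$. Finally
$w_2(0)=-\lambda^4$, so $x_m(0)\ge2$ for all $m\ge2$.

(ii) This is clear for $n=1$. If it holds for $n$, then by (i) the values
of $x_{n+1}$ on $W_{n+1}=W_n\cup Z_n$ alternate in sign, the first and
last being negative. Since $x_{n+1}$ has degree $2^{n+1}$ and is positive
near $\pm\infty$, the statement follows for $n+1$.

(iii) Each band of level $n$ contains a point of $Z_n$. Apply (F1) and
(F2).
\end{proof}

For $n\ge2$, a \emph{cell of level $n$} is a closed interval between two
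consecutive points of $W_n$. On such a cell $x_n$ is at most $-2$ at one
endpoint and at least $2$ at the other. Its unique zero divides the cell
into two cells of level $n+1$. For an interval $J$ let
$N_n(J)=\#(W_n\cap J)$. Then
\begin{equation}\label{count}
|N_{n+1}(J)-2N_n(J)|\le1 ,
\end{equation}
and $N_n(J)\to\infty$ if the interior of $J$ meets $\Sigma$.

For a compact interval $J$ with center $c_J$, we put
\[
A_J(\zeta)=c_J+|J|\zeta,\qquad z_J=A_J(i).
\]

\begin{lemm}\label{normal}
Let $J_k$ be intervals and $n_k$ positive integers. Assume one of the
following.

{\rm(a)} The numbers $x_{n_k}(z_{J_k})$ are bounded.

{\rm(b)} For some $c>0$, each $J_k$ meets a band of level $n_k$ in an
interval of length at least $c|J_k|$.

\noindent Then the polynomials $x_{n_k}\circ A_{J_k}$ are locally
uniformly bounded in $\C$. Every nonconstant limit omits $[-2,2]$ in
$\HH$.
\end{lemm}

\begin{proof}
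By (F1), $g_n=\gamma(x_n/2)$ is positive and harmonic in $\HH$, and
$2\sinh g_n\le|x_n|\le2\cosh g_n$. Under (a), Harnack's inequality gives
uniform bounds on compact subsets of $\HH$. These extend to $\C$, because
$|x_n(t+iy)|$ is an increasing function of $|y|$.

Assume (b), and let $I$ be the band. Write $x_n=2\cos\theta$ on $I$, with
$\theta$ running through $[0,\pi]$. At some interior point $t$ we have
$|\theta'(t)|=\pi/|I|$. As $y\to0$, $g_n(t+iy)/y$ increases to
$|\theta'(t)|$, so $g_n(t+i|I|)\le\pi$. By Harnack's inequality and the
monotonicity of $|x_n|$, we get $|x_n(s+iy)|\le C$ for $s\in I$ and
$0\le y\le|I|$. Taking $s\in I\cap J_k$ and $y=c|J_k|$, and using
Harnack's inequality again, we obtain (a).

The last assertion follows from (F1) and Hurwitz's theorem.
\end{proof}

\begin{lemm}\label{delta}
The product \eqref{Delta} converges to a holomorphic function without
zeros on $(\C\setminus\R)\cup(\Omega\setminus\Sigma)$.

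{\rm(i)} If $n$ is odd and $|x_n(z)|,|x_{n+1}(z)|\ge4$, then at $z$
\begin{equation}\label{tail}
\log|\Delta|=\log|x_n|-\tfrac12\log|v_n|+O(1/|x_n|),
\end{equation}
with an absolute implied constant.

{\rm(ii)} $\Delta\in[-1,1]$ on $\Omega\setminus\Sigma$, and
$\Delta\notin[-1,1]$ on $\HH$.
\end{lemm}

\begin{proof}
If $|x_n|,|x_{n+1}|\ge4$, then \eqref{trace} gives
$|x_{n+2}|\ge7|x_{n+1}|$, so $|x_m|$ grows at least geometrically from
then on.

Every point of the stated set satisfies $|x_n|,|x_{n+1}|>4$ for some $n$.
Indeed, if $E\in\Omega\setminus\Sigma$, then $x_n,x_{n+1}<-2$ for some
$n\geq2$, and so $w_{n+2},w_{n+3}>16$. If $z=E+iy$ with $y\ne0$, choose
$c=\pm2$ with $|x_n(E)-c|\ge2$. The zeros of $x_n-c$ lie in a fixed
interval $[-C,C]$, so
\[
|x_n(z)-c|\ge2\bigl(1+y^2/(|E|+C)^2\bigr)^{2^{n-1}}\longrightarrow\infty .
\]
Hence the product converges locally uniformly. The zeros and poles of its
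factors lie in $\Sigma$.

By \eqref{wv}, $v_{n+2}/v_n=w_{n+1}w_{n+2}=w_{n+2}^2/x_n^2$. By
induction, for odd $n$,
\[
\Delta^2=\frac{x_n^2}{v_n}\prod_{j\ge1}
\Bigl(\frac{x_{n+2j}}{x_{n+2j}-2}\Bigr)^2 .
\]
This proves (i). It also shows that, along odd $n$,
\begin{equation}\label{ratio}
1-\Delta^{-2}=\lim\frac{x_n^2-v_n}{x_n^2}=\lim\frac{x_{n+1}}{x_n^2}.
\end{equation}
On $\Omega\setminus\Sigma$, $\Delta$ is real and $x_{n+1}<0$ for large
$n$. Hence $\Delta^2\le1$ there.

Let $s\ge0$. By Lemma~\ref{zeros}, $x_{n+1}+sx_n^2$ is negative on $Z_n$,
and positive on $W_n$ and near $\pm\infty$. So all its $2^{n+1}$ zeros
are real. Thus $x_{n+1}/x_n^2$ omits $(-\infty,0]$ in $\HH$. The limit
\eqref{ratio} is not constant, since $\Delta(iy)\to\infty$ as
$y\to\infty$. By Hurwitz's theorem it omits $(-\infty,0]$ as well, which
gives $\Delta\notin[-1,1]$.
\end{proof}

It follows that $u$ is positive and harmonic in $\HH$, and extends
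continuously by $0$ to $\Omega\setminus\Sigma$. By Herglotz's theorem,
\begin{equation}\label{herglotz}
u(z)=\alpha\im z+\int_\R\frac{\im z}{|z-t|^2}\,d\tilde\mu(t)
\end{equation}
for some $\alpha\ge0$ and a locally finite measure $\tilde\mu$. The
measure $\mu$ of \eqref{mu} is the restriction of $\tilde\mu$ to
$\Omega$. It is finite and carried by $\Sigma$.

\begin{lemm}\label{support}
$\operatorname{supp}\mu=\Sigma$.
\end{lemm}

\begin{proof}
By Lemma~\ref{zeros}(iii), it is enough to show that $u$ is unbounded
near each $d\in Z_m$. For $j\ge m+3$ we have $w_j(d)=0$ and
$|x_{j-1}(d+iy)|\ge|x_{j-1}(d)|=2$. Hence
$|w_{j+1}(d+iy)|\ge4|w_j(d+iy)|$.

For large odd $n$ choose $y_n>0$ with $|w_n(d+iy_n)|=10$. Then
$y_n\to0$, because $|w_n(d+iy)|$ increases with $y$ and tends to
$\infty$ with $n$ for each $y>0$. At $d+iy_n$ we have $|x_n|\ge8$,
$|x_{n+1}|\ge38$ and
\[
|v_n|\le|v_{m+2}|\prod_{j=m+3}^n\bigl(10\cdot4^{j-n}\bigr)\longrightarrow0 .
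\]
By \eqref{tail}, $u(d+iy_n)\to\infty$.
\end{proof}

\section{Intervals with bounded $u$}

From now on, $J$ and $J'$ denote compact subintervals of $\Omega$.

\begin{prop}\label{porous}
For every $M>0$ there is $c>0$ such that every $J$ with $u(z_J)\le M$
contains an interval of length $c|J|$ disjoint from $\Sigma$.
\end{prop}

\begin{proof}
Let $J=J_k$ be a sequence in which the longest subinterval disjoint from
$\Sigma$ has length $o(|J|)$. We show that $u(z_J)\to\infty$ along a
subsequence. We omit the index $k$ and pass to subsequences freely. A
sequence of polynomials $p$ is said to \emph{converge} if $p\circ A_J$
converges locally uniformly in $\C$.

\smallskip\noindent\emph{Step 1.}
Let $J'\subset J$ with $|J'|/|J|$ bounded below, and let $m=m_k$ be such
that $N_m(J')$ is bounded. We claim that $x_m$ or $x_{m+1}$ converges.
By \eqref{count}, $J'$ meets a bounded number of bands of levels $m$ and
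$m+1$. By (F2), the rest of $J'$ consists of a bounded number of
intervals disjoint from $\Sigma$. So one band covers a fixed proportion
of $J$, and Lemma~\ref{normal}(b) applies.

Let $m(J')$ be the least $m$ with $N_m(J')\ge2$. By \eqref{count},
$N_{m(J')}(J')\le3$. For $l\ge m(J')$ the interval $J'$ contains at least
$2^{l-m(J')}$ cells of level $l$, and $x_l$ takes the values $0$ and $2$
on each of them.

\smallskip\noindent\emph{Step 2.}
By Step 1, $x_n$ converges for some $n\in\{m(J),m(J)+1\}$. Any limit of
polynomials $x_l$ with $l\ge n$ is nonconstant, since it takes the values
$0$ and $2$. By Step 1 again, $x_{n+1}$ or $x_{n+2}$ converges. In the
second case $x_{n+1}$ converges too, by the identity
$w_{n+1}=w_{n+2}/x_n^2$ and the maximum principle. So $x_{n+j}$ has a
limit $\tilde x_j$ for every $j\ge0$, and $v_n$ has a limit $\tilde v$.
The rescaled spectrum becomes dense in $[-\frac12,\frac12]$, so (F2)
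gives
\begin{equation}\label{noescape}
\min(|\tilde x_j|,|\tilde x_{j+1}|)\le2
\quad\text{on }[-\tfrac12,\tfrac12],\quad j\ge0 .
\end{equation}

\smallskip\noindent\emph{Step 3.}
We claim that $\tilde v\equiv0$. Otherwise $v_n\ge c$ on an interval
$J'\subset J$ with $|J'|\ge c|J|$. Put $m=\max(m(J'),n+1)$. If
$m-n\to\infty$, then by Step 1 one of $x_m$, $x_{m+1}$ has a nonconstant
limit while having at least $2^{m-n}$ zeros in $J$. This contradicts
Hurwitz's theorem. So we may assume that $m-n$ is constant.

Choose a cell $I_m\subset J'$ of level $m$. For $l\ge m$, let
$I_{l+1}\subset I_l$ be the cell of level $l+1$ on which $x_l\le0$. On
$I_{m+1}$ we have $w_m\ge2$. Since $x_n,\dots,x_{m-2}$ are bounded on
$J$, \eqref{wv} shows that $w_{n+1},\dots,w_m$, and hence $v_m$, are
bounded below on $I_{m+1}$ by a positive constant $c'$ independent of
$k$. Therefore $v_l\ge2^{l-m}c'$ on $I_{l+1}$.

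Fix $l-m$ so that $2^{l-m}c'\ge5$. The cell $I_{l+1}$ contains a point
where $x_l=-2$. At this point
\[
x_{l+1}=2-v_l\le-3,\qquad x_{l+2}=2-4w_{l+1}\le-18 .
\]
Letting $k\to\infty$, we contradict \eqref{noescape}.

\smallskip\noindent\emph{Step 4.}
Now $\tilde x_{j+1}=\tilde x_j^2-2$ for all $j$, and
$\tilde x_0(i)\notin[-2,2]$ by Lemma~\ref{normal}. So
$\tilde x_j(i)\to\infty$. Fix $j$ such that $n+j$ is odd and
$|\tilde x_j(i)|,|\tilde x_{j+1}(i)|>4$. Since $v_{n+j}(z_J)\to0$,
\eqref{tail} gives $u(z_J)\to\infty$.
\end{proof}

\section{Intervals with large $u$}

We call $J$ \emph{$M$-deep} if $u(z_J)\ge M$ and
$\dist(J,\partial\Omega)\ge M|J|$. For $\theta\in\HH$ put
\[
\psi(\theta)=-\log|1-e^{i\theta}|,\qquad
F(\theta)=\im\theta+\sum_{j\ge1}\psi(2^j\theta).
\]
Over a deep interval, the earlier generations contribute to $u$ only
through one polynomial with real zeros, and the later ones through $F$.

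\begin{lemm}\label{model}
Let $J_k$ be $k$-deep. Along a subsequence there are polynomials $q_k$
with only real zeros, and numbers $a\in[1,7]$, $b\in\R$, such that
\[
u(A_{J_k}(\zeta))+\tfrac12\log|q_k(\zeta)|\longrightarrow F(a\zeta+b)
\]
locally uniformly in $\HH$.
\end{lemm}

\begin{proof}
We keep the conventions of the previous proof. Let $n$ be the least odd
integer such that $|x_m(z_J)|\ge4$ for all $m\ge n$. Then $n\to\infty$.
Otherwise, since $|J|\to0$, the points $z_J$ would accumulate at a point
of $\overline\Omega\setminus\Sigma=\Omega\setminus\Sigma$, where $u$
vanishes.

By \eqref{tail}, $v_n=o(|x_n|^2)$ at $z_J$. Hence
$v_{n-1}=v_n/w_n=o(|x_n|)$ and $x_{n-1}^2=x_n+2+o(|x_n|)$ at this point.
If $|x_n|\ge1000$, then $|x_{n-1}|\ge30$ and $v_{n-1}=o(|x_{n-1}|^2)$.
Repeating the argument gives $|x_{n-2}|\ge5$, against the minimality of
$n$. So $4\le|x_n(z_J)|<1000$ and $v_n(z_J)\to0$.

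By Lemma~\ref{normal}(a), $x_n$ and $x_{n+1}$ converge, and so each
$x_{n+j}$ has a limit $\tilde x_j$. The limit of $v_n$ vanishes at $i$,
hence identically, by Hurwitz's theorem. Thus
$\tilde x_{j+1}=\tilde x_j^2-2$.

The sets $A_J^{-1}(\Omega)$ exhaust $\R$. So $\tilde x_1\le2$ on $\R$,
that is, $|\tilde x_0|\le2$ on $\R$. Since $|\tilde x_0(i)|\ge4$, the
function $\tilde x_0$ is not constant. Therefore $\gamma(\tilde x_0/2)$
is positive and harmonic in $\HH$ and vanishes continuously on $\R$, so
it equals $a\im\zeta$. It follows that
\[
\tilde x_j=2\cos(2^j\theta),\qquad\theta=a\zeta+b,
\]
for some real $b$. The bounds $4\le|\tilde x_0(i)|\le1000$ give
$a\in[1,7]$.

Fix a compact subset of $\HH$ and a large even $j$. For large $k$,
\eqref{tail} and \eqref{wv} give, on the image of this set under $A_J$,
\[
\log|\Delta|+\tfrac12\log|v_n|
=\log|x_{n+j}|-\tfrac12\sum_{l=1}^j\log|w_{n+l}|+O(1/|x_{n+j}|).
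\]
We have
$\frac12\log|2-2\cos(2^l\theta)|=2^{l-1}\im\theta-\psi(2^l\theta)$, and
$\log|2\cos(2^j\theta)|-2^j\im\theta\to0$ as $j\to\infty$. Letting
$k\to\infty$ and then $j\to\infty$, we see that the left side tends to
$F(\theta)$. Finally $u\circ A_J\to\infty$ locally uniformly by Harnack's
inequality, so $u=\log|2\Delta|+o(1)$. Take $q_k=\frac14v_n\circ A_J$.
\end{proof}

We measure the oscillation of $u$ over $J$ by
\[
Y(J)=1+|J|\sup_{t\in J}|\nabla u(t+i|J|)| .
\]
Always $Y(J)\le1+Cu(z_J)$. Divide $J$ into $2^K$ equal intervals, and let
$J^K_t$ be the one containing $t$. We write $\|\cdot\|_p$ for the $L^p$
norm in $t\in J$ with respect to normalized Lebesgue measure.

\begin{prop}\label{deep}
There is a constant $C_0$ with the following property. For every $K\ge4$
there is $M_K$ such that, for every $M_K$-deep interval $J$,

{\rm(i)} $Y(J')\le C_0(Y(J)+K)$ if $J'\subset J$ and $|J'|\ge2^{-K}|J|$;

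{\rm(ii)} $\|Y(J^K_t)\|_4\le C_0(2^{-K/4}Y(J)+1)$;

{\rm(iii)} $\bigl|\,\|u(t+i2^{-K}|J|)-u(z_J)\|_2-\frac\pi2\sqrt K\,\bigr|
\le C_0(Y(J)+\log K)$.

\noindent Moreover,

{\rm(iv)} for every $\varepsilon>0$ there is $M$ such that
$Y(J)\le\varepsilon u(z_J)$ for all $M$-deep $J$.
\end{prop}

\begin{proof}
Fix $K$. The functions in Lemma~\ref{model} are harmonic, so their
gradients converge too. Arguing by contradiction, it suffices to prove
(i)--(iii) with an absolute constant under the following assumption: for
$\zeta=s+i\eta$ with $|s|\le\frac12$ and $2^{-K}\le\eta\le1$,
\begin{equation}\label{decomp}
u(A_J(\zeta))=-\tfrac12\log|q(\zeta)|+F(a\zeta+b)+e(\zeta),
\qquad|e|+|\nabla e|\le1,
\end{equation}
where $q$ has only real zeros, $a\in[1,7]$ and $b\in\R$.

Put $\Lambda=|q'(i)/q(i)|$. By \eqref{decomp}, $\Lambda\le CY(J)$. Let
$\rho$ run over the zeros of $q$, with multiplicity. Then
$\sum_\rho(1+\rho^2)^{-1}=-\im(q'/q)(i)\le\Lambda$. So at most $2\Lambda$
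zeros satisfy $|\rho|\le1$, and
\begin{equation}\label{qbound}
\Bigl|\frac{q'}q(\zeta)\Bigr|
=\Bigl|\frac{q'}q(i)+\sum_\rho\frac{i-\zeta}{(\zeta-\rho)(i-\rho)}\Bigr|
\le C\Lambda+C\sum_{|\rho|\le1}\frac1{|\zeta-\rho|}.
\end{equation}
Also $|\nabla\psi(\theta)|=1/|e^{-i\theta}-1|$. Hence
$1+\eta|\nabla(u\circ A_J)(\zeta)|\le C\,\Xi(\zeta)$, where
\[
\Xi(\zeta)=1+\eta\Lambda+\sum_{|\rho|\le1}\frac{\eta}{|\zeta-\rho|}
+\sum_{j\ge1,\ 2^j\eta\le1}
\frac{2^j\eta}{2^j\eta+\dist(2^j(as+b),2\pi\mathbb Z)} .
\]
The function $\Xi$ changes by a bounded factor when $s$ moves by at most
$\eta$. So $Y(J')\le C\,\Xi(s+i\eta)$ whenever $A_J(s)\in J'\subset J$
and $|J'|=\eta|J|$. Every term of the two sums is at most $1$, which
gives (i). Their $L^4(ds)$ norms are $O(\eta^{1/4})$ and
$O((2^j\eta)^{1/4})$ respectively. So
$\|\Xi\|_4\le C(1+\Lambda\eta^{1/4})$, which gives (ii).

We turn to (iii). By \eqref{qbound}, $(q'/q)(s+i\eta)$ has $L^4(ds)$ norm
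at most $C\Lambda\eta^{-3/4}$. Integrating horizontally from $i$ and then
downwards, we get
\[
\bigl\|\log|q(s+i2^{-K})/q(i)|\,\bigr\|_2\le C\Lambda .
\]
It remains to show that $F(a(s+i2^{-K})+b)$ has $L^2(ds)$ norm
$\frac\pi2\sqrt K+O(\log K)$. From
$\psi(\theta)=\re\sum_{m\ge1}e^{im\theta}/m$ we obtain
\[
f_\epsilon(\phi):=\sum_{j\ge0}\psi(2^j(\phi+i\epsilon))
=\sum_{l\text{ odd}}\sum_{j\ge0}\frac{2-2^{-j}}{l}\,
e^{-2^jl\epsilon}\cos(2^jl\phi).
\]
For $0<\epsilon\le7$, the mean of $f_\epsilon^2$ over a period is
therefore
\[
\frac12\sum_{l\text{ odd}}\frac{4\log_2(1/\epsilon)+O(\log2l)}{l^2}
=\frac{\pi^2}4\log_2\frac1\epsilon+O(1).
\]
Let $p=\lceil\log_2K\rceil$. The term $\im\theta$ and the first $p$ terms
of the series for $F$ have total $L^2(ds)$ norm $O(p)$. The remaining
terms add up to $f_\epsilon(2^{p+1}(as+b))$ with $\epsilon=2^{p+1-K}a$.
Here the argument runs through an interval of length at least $2K$. So
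the mean square is $(1+O(1/K))(\frac{\pi^2}4(K-p)+O(1))$, and (iii)
follows.

Suppose that (iv) fails along $k$-deep intervals $J_k$, and apply
Lemma~\ref{model}. The bound by $\Xi$ at $\eta=1$ gives
$Y(J_k)\le C(1+\Lambda_k)$, so $\Lambda_k\ge c\varepsilon u(z_{J_k})\to\infty$.
The functions $q_k'/(\Lambda_kq_k)$ map $\HH$ to the lower half-plane and
have modulus $1$ at $i$. So a subsequence converges to a function
$\varphi$ with $\im\varphi\le0$ and $|\varphi(i)|=1$. Since $u>0$,
Lemma~\ref{model} shows that
\[
G(\zeta):=\re\int_i^\zeta\varphi
=\lim\frac1{\Lambda_k}\log\Bigl|\frac{q_k(\zeta)}{q_k(i)}\Bigr|
\le\limsup\frac{2u(z_{J_k})}{\Lambda_k}\le\frac C\varepsilon
\]
throughout $\HH$. If $\varphi\equiv\pm1$, then $G=\pm\re\zeta$. Otherwise
$\im\varphi<0$, and Harnack's inequality gives
$\frac d{d\eta}G(i\eta)=-\im\varphi(i\eta)\ge c/\eta$ for $\eta\ge1$. In
both cases $G$ is unbounded above, a contradiction.
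\end{proof}

We now pass from $u$ to the density
\[
X(J)=\pi\mu(J)/|J| .
\]
By \eqref{herglotz}, $X(J)\le4u(z_J)$. We call $J$ \emph{admissible} if
$\dist(J,\partial\Omega)\ge M_*|J|$. The large constant $M_*$ is chosen
in the next proof and increased once more in Lemma~\ref{survive}.
Subintervals of admissible intervals are admissible.

\begin{cor}\label{density}
The measure $\mu$ has no atoms. If $J$ is admissible and $J'\subset J$,
then
\begin{gather}
|X(J)-u(z_J)|\le CY(J),\qquad Y(J)+u(z_J)\le C(1+X(J)),\label{XY}\\
Y(J')+|X(J')-X(J)|\le CY(J)\,(|J|/|J'|)^{1/2}.\label{growth}
\end{gather}
If in addition $J$ is $M_K$-deep, then
\begin{equation}\label{var}
\Bigl|\,\|X(J^K_t)-X(J)\|_2-\frac\pi2\sqrt K\,\Bigr|\le C(Y(J)+\log K).
\end{equation}
\end{cor}

\begin{proof}
Fix $K_0$ with $C_0(1+K_0)\le2^{K_0/2}$, and take $M_*\ge M_{K_0}$.
Suppose first that $|J'|\ge2^{-K_0}|J|$. If $u(z_J)\ge M_{K_0}$, then
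$Y(J')\le2^{K_0/2}Y(J)$ by Proposition~\ref{deep}(i). If not, then
$Y(J')\le C$ by Harnack's inequality. Iterating, we get the bound for
$Y(J')$ in \eqref{growth} for all $J'\subset J$. With $\ell=|J|$, this
gives, for $t\in J$ and $0<y\le\ell$,
\begin{equation}\label{grad}
y|\nabla u(t+iy)|+|u(t+iy)-u(z_J)|\le CY(J)(\ell/y)^{1/2},
\end{equation}
where the second term is bounded by integrating the first. In particular
$yu(t+iy)\to0$, so $\mu$ has no atoms.

Let $m(y)=\int_Ju(t+iy)\,dt$, so that $m(0^+)=\pi\mu(J)$. Since $u$ is
harmonic, $|m''(y)|\le2\sup_{t\in J}|\nabla u(t+iy)|$. By Taylor's
formula and \eqref{grad},
\[
|m(0^+)-m(\ell)|\le\ell|m'(\ell)|+\int_0^\ell y|m''(y)|\,dy\le C\ell Y(J).
\]
As $|m(\ell)/\ell-u(z_J)|\le Y(J)$, the first inequality of \eqref{XY}
follows. Together with \eqref{grad}, it completes the proof of
\eqref{growth}. By Proposition~\ref{deep}(iv) we can increase $M_*$ so
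that $X(J)\ge u(z_J)/2$ whenever $u(z_J)\ge M_*$. This gives the second
inequality of \eqref{XY}. Finally
$|X(J^K_t)-u(t+i2^{-K}\ell)|\le CY(J^K_t)$, so \eqref{var} follows from
Proposition~\ref{deep}(ii) and (iii).
\end{proof}

\section{The dyadic martingale}

Let $D_0$ be an admissible dyadic interval with $\mu(D_0)>0$. For
$E\in D_0$, let $D_n$ be the dyadic interval of length $2^{-n}|D_0|$ that
contains $E$. We ignore the countably many dyadic rationals. Put
$X_n=X(D_n)$ and $Y_n=Y(D_n)$. Under normalized Lebesgue measure, $X_n$
is a nonnegative martingale. By Lemma~\ref{support}, $X_n>0$ if and only
if the interior of $D_n$ meets $\Sigma$.

We use Skorokhod's embedding. Let $B$ be a Brownian motion started at
$X_0$, let $T$ be its hitting time of $0$, and let $T_0=0$. Given $D_n$,
the values of $X$ on its two halves are $X_n\pm\delta_n$, with
$0\le\delta_n\le X_n$. Let $T_{n+1}$ be the first time $t\ge T_n$ with
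$|B_t-X_n|=\delta_n$. Let $D_{n+1}$ be the half on which $X$ equals
$B_{T_{n+1}}$, chosen by an independent fair coin if $\delta_n=0$.

Under the resulting probability $\PP$, the point $E=\bigcap D_n$ is
uniform in $D_0$. We have $X_n=B_{T_n}$ and $\{X_n>0\}=\{T_n<T\}$, and
$B_t\le2X_n$ for $T_n\le t\le T_{n+1}$. Let $\cF_n$ be generated by $B$
up to time $T_n$ and by the first $n$ coins. Each $T_{n+1}-T_n$ is
$\delta_n^2$ times an exit time from $(-1,1)$. With \eqref{growth}, this
gives
\begin{equation}\label{clock}
\begin{gathered}
\EE[T_{n+K}-T_n\mid\cF_n]=\EE[(X_{n+K}-X_n)^2\mid\cF_n],\\
\EE[(T_{n+K}-T_n)^2\mid\cF_n]\le C_KY_n^4 .
\end{gathered}
\end{equation}

Let $\QQ$ be the Doob transform of $\PP$. It has density
$B_{t\wedge T}/X_0$ on the $\sigma$-field generated by the coins and by
$B$ up to time $t$. Under $\QQ$, $B$ is the modulus of a
three-dimensional Brownian motion (see \cite{RY99}). By optional
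stopping, $T_n<\infty$ $\QQ$-a.s., and $\QQ$ has density $X_n/X_0$ on
$\cF_n$. Hence the $\QQ$-law of $E$ is $\mu|_{D_0}/\mu(D_0)$.

\begin{lemm}\label{survive}
If $M_*$ is large enough, there are constants $c_1,C>0$, independent of
$D_0$, such that for all $n\ge1$
\begin{align}
\PP(X_n>0,\ T_n\le c_1n)&\le C(1+X_0)e^{-c_1n},\label{slow}\\
\PP(X_n>0)&\le C(1+X_0)n^{-1/2}.\label{alive}
\end{align}
\end{lemm}

\begin{proof}
Fix $K$ so large that $C_02^{-K/4}\le\frac12$, and that \eqref{var}
forces $\|X(J_t^K)-X(J)\|_2\ge1$ whenever $Y(J)\le4C_0$. Take
$M_*\ge M_K$. By Proposition~\ref{porous} there is $j\ge1$ such that
$\PP(X_{n+j}=0\mid\cF_n)\ge2^{-j}$ whenever $u(z_{D_n})<M_K$. Put
$n'=n+j$ in that case, and $n'=n+K$ otherwise. Let
\[
V_n=\mathbf 1_{\{X_n>0\}}\,e^{-T_n}(1+\beta Y_n).
\]
We claim that $\EE[V_{n'}\mid\cF_n]\le(1-c)V_n$ for suitable $\beta\in(0,1)$ and
$c>0$. We may assume that $X_n>0$.

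If $u(z_{D_n})\ge M_K$ and $Y_n>4C_0$, then
$\EE[Y_{n'}\mid\cF_n]\le\frac34Y_n$ by Proposition~\ref{deep}(ii). The
claim follows for every $\beta$, with $c$ depending on $\beta$.

In the remaining cases $Y_n$ is bounded, and so $Y_{n'}\le C'$ by
\eqref{growth}. Moreover
\[
\EE[\mathbf 1_{\{X_{n'}>0\}}e^{-(T_{n'}-T_n)}\mid\cF_n]\le1-c'
\]
for a constant $c'>0$. When $u(z_{D_n})<M_K$, this follows from the
choice of $j$. Otherwise $T_{n'}-T_n$ has conditional mean at least $1$
and bounded conditional second moment by \eqref{clock}, and the
Paley--Zygmund inequality applies. Taking $\beta$ with
$\beta C'\le c'/2$ proves the claim.

Each step $n\mapsto n'$ has length at most $K+j$, and
$\mathbf 1_{\{X_n>0\}}e^{-T_n}$ is nonincreasing in $n$. Iterating the
claim and using \eqref{XY}, we get
\[
\EE[\mathbf 1_{\{X_n>0\}}e^{-T_n}]\le C(1+X_0)e^{-2c_1n}
\]
for some $c_1>0$. Markov's inequality gives \eqref{slow}. Since
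$\PP(T>t)\le X_0/\sqrt t$, \eqref{alive} follows.
\end{proof}

\begin{lemm}\label{lln}
$\QQ$-almost surely, $X_n\to\infty$ and $T_n/n\to\pi^2/4$.
\end{lemm}

\begin{proof}
Under $\QQ$, $1/X_n$ is a nonnegative supermartingale with mean
$\PP(X_n>0)/X_0$, which tends to $0$. So $X_n\to\infty$.

Fix a large $K$. We have $X_n\le4u(z_{D_n})$ and $X_n\le2^nX_0$. So by
Proposition~\ref{deep}(iv), \eqref{XY} and \eqref{growth}, there is $M$
such that $X_n\ge M$ implies that $D_n$ is $M_K$-deep and that
$|X_{n+K}/X_n-1|\le1/K$. On $\{X_n\ge M\}$, the conditional expectations
of a nonnegative $\cF_{n+K}$-measurable variable under $\QQ$ and under
$\PP$ therefore agree up to a factor in $[1-1/K,1+1/K]$. By
Proposition~\ref{deep}(ii), \eqref{var} and \eqref{clock}, on this event
\begin{gather}
\EE_\QQ[Y_{n+K}^p\mid\cF_n]\le\tfrac12Y_n^p+C\qquad(p=2,4),\label{drift}\\
\Bigl|\EE_\QQ[T_{n+K}-T_n\mid\cF_n]-\frac{\pi^2}4K\Bigr|
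\le C\sqrt K(\log K)\,Y_n^2,\label{mean}
\end{gather}
with $C$ independent of $K$.

On $\{X_n<M\}$, $Y_{n+K}$ is bounded, by \eqref{XY} and \eqref{growth}.
Hence $\sup_m\EE_\QQ Y_{mK}^4<\infty$. By \eqref{clock} and the bound
$X_{n+K}\le2^KX_n$, the second moments of $T_{(m+1)K}-T_{mK}$ under $\QQ$
are bounded too. So the strong law for martingale differences applies to
both $Y_{(m+1)K}^2$ and $T_{(m+1)K}-T_{mK}$, after subtracting their
conditional means given $\cF_{mK}$.

Almost surely, \eqref{drift} and \eqref{mean} hold for all large $n$.
From \eqref{drift} we get $\limsup_N N^{-1}\sum_{m<N}Y_{mK}^2\le2C$. Then
\eqref{mean} and the monotonicity of $T_n$ give
\[
\limsup_{n\to\infty}\Bigl|\frac{T_n}n-\frac{\pi^2}4\Bigr|
\le C\,\frac{\log K}{\sqrt K}\qquad\QQ\text{-a.s.}
\]
Let $K\to\infty$.
\end{proof}

\section{Hausdorff measure and Minkowski content}

The maximal admissible dyadic intervals cover $\Omega$. Those of length
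$2^{-g}$ lie within $C2^{-g}$ of $\partial\Omega$. For $E\in\Omega$,
define the upper density
\[
\Theta(E)=\limsup_{J\ni E,\ |J|\to0}\frac{\mu(J)}{h(|J|)} .
\]

\begin{lemm}\label{lil}
$\Theta(E)=(2\log2)^{-1/2}$ for $\mu$-almost every $E$.
\end{lemm}

\begin{proof}
We work under $\QQ$ in a fixed $D_0$. Since $X_n\to\infty$,
Proposition~\ref{deep}(iv) and Corollary~\ref{density} give
$\delta_n=o(X_n)$. So for $t\in[T_n,T_{n+1}]$ we have $B_t\sim X_n$, and
$t\sim\pi^2n/4$ by Lemma~\ref{lln}. The law of the iterated logarithm for
three-dimensional Brownian motion states that
$\limsup B_t/\sqrt{2t\log\log t}=1$. Hence
\[
\limsup_{n\to\infty}\frac{X_n}{\sqrt{n\log\log n}}=\frac\pi{\sqrt2}.
\]

Let $J\ni E$ with $|D_{n+1}|<|J|\le|D_n|$. The segment from $z_J$ to
$z_{D_n}$ has bounded hyperbolic length. On it $u\to\infty$ by Harnack's
inequality, and so $(\im z)|\nabla\log u(z)|\to0$ by
Proposition~\ref{deep}(iv). Together with \eqref{XY}, this gives
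$X(J)\sim u(z_J)\sim u(z_{D_n})\sim X_n$, uniformly in $J$. Since
$h(|J|)\sim|J|\sqrt{(\log2)\,n\log\log n}$ and $\mu(J)=|J|X(J)/\pi$, the
lemma follows.
\end{proof}

Lemma~\ref{lil} says nothing about the $\mu$-null part of $\Sigma$. The
next lemma deals with it.

\begin{lemm}\label{thin}
$\cH^h(\{E\in\Sigma\cap\Omega:\Theta(E)=0\})=0$.
\end{lemm}

\begin{proof}
It suffices to work in one interval $D_0$ as in Sect.~5. Fix
$\varepsilon>0$ with $16\varepsilon^2<c_1/2$. Let $\mathcal A_n$ be the
set of $E\in D_0$ such that $X_n>0$ and
\[
\max_{i\le m}X_i\le\varepsilon\sqrt{m\log\log n}
\quad\text{for all }m\in[\sqrt n,n].
\]
A point of $\Sigma\cap D_0$ with $\Theta(E)=0$ satisfies
$X_i=o(\sqrt{i\log\log i})$, so it lies in $\mathcal A_n$ for all large
$n$. The set $\mathcal A_n$ is a union of $2^n\PP(\mathcal A_n)$
intervals of length $2^{-n}|D_0|$. It is therefore enough to prove that
\begin{equation}\label{goal}
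\sqrt{n\log\log n}\;\PP(\mathcal A_n)\longrightarrow0 .
\end{equation}
In the rest of the proof, constants may depend on $D_0$.

By \eqref{slow}, outside an event of probability $Ce^{-c_1\sqrt n}$, we
have $T_m>c_1m$ on $\mathcal A_n$ for all $m\in[\sqrt n,n]$. In that case
$T>c_1n$ and $B_{c_1m}\le2\max_{i\le m}X_i$. So the event
\[
\mathcal G_n=\bigl\{B_{c_12^l}\le2\varepsilon\sqrt{2^l\log\log n}
\ \text{ for all $l$ with }\sqrt n\le2^l\le n\bigr\}
\]
occurs. By the Cauchy--Schwarz inequality and the bound
$\EE_\QQ B_t^{-2}\le C/t$,
\[
\PP(\mathcal G_n,\ T>c_1n)
=X_0\,\EE_\QQ\bigl[\mathbf 1_{\mathcal G_n}/B_{c_1n}\bigr]
\le Cn^{-1/2}\,\QQ(\mathcal G_n)^{1/2}.
\]

Under $\QQ$, write $B=|\mathbf W|$ with $\mathbf W$ a three-dimensional
Brownian motion. On $\mathcal G_n$, the increments of $\mathbf W$ over
the intervals $[c_12^{l-1},c_12^l]\subset[c_1\sqrt n,c_1n]$ have length
at most $4\varepsilon\sqrt{2^l\log\log n}$. These increments are
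independent, and there are at least $c\log n$ of them. By the Gaussian
tail estimate and the choice of $\varepsilon$, each exceeds its bound
with probability at least $(\log n)^{-1/2}$ when $n$ is large. Hence
$\QQ(\mathcal G_n)\le\exp(-c\sqrt{\log n})$, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the density theorem of Rogers and Taylor \cite{RT61} in the
following form. For a Borel set $S\subset\Omega$ and $0<\kappa<\infty$,
\begin{align}
\Theta\le\kappa\text{ on }S\quad&\Longrightarrow\quad
\mu(S)\le\kappa\,\cH^h(S),\label{RT1}\\
\Theta\ge\kappa\text{ on }S\quad&\Longrightarrow\quad
\mu(S)\ge\kappa\,\cH^h(S).\label{RT2}
\end{align}
We recall why the constants are exact. The first implication is the mass
distribution principle. For the second, take $\kappa'<\kappa$ and an open
set $U\supset S$. Vitali's selection gives disjoint intervals
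$J_i\subset U$, as short as we wish, with $\mu(J_i)>\kappa'h(|J_i|)$ and
$S\subset\bigcup_{i\le N}J_i\cup\bigcup_{i>N}5J_i$ for every $N$. Since
$h(5r)\le5h(r)$ for small $r$, letting $N\to\infty$ gives
$\kappa'\cH^h(S)\le\mu(U)$.

Let $S_0$ be the set of $E\in\Sigma\cap\Omega$ with
$\Theta(E)=(2\log2)^{-1/2}$. By \eqref{RT1} and \eqref{RT2},
$\cH^h=\sqrt{2\log2}\,\mu$ on $S_0$. By Lemma~\ref{lil},
$\mu(\Sigma\setminus S_0)=0$. By \eqref{RT2} with $\kappa=1/k$,
$k=1,2,\dots$, the part of $\Sigma\setminus S_0$ where $\Theta>0$ is
$\cH^h$-null. The part where $\Theta=0$ is $\cH^h$-null by
Lemma~\ref{thin}, and $\Sigma\setminus\Omega$ is finite. This proves the
formula for $\cH^h(\Sigma\cap S)$. The remaining assertions hold because
$\mu$ is finite and has support $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mink}]
We first show that, in the setting of Sect.~5,
\begin{equation}\label{asym}
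\lim_{n\to\infty}\sqrt n\,\PP(X_n>0)=L,\qquad
L:=\frac2\pi\sqrt{\frac2\pi}\,X_0 .
\end{equation}
By Lemma~\ref{lln} and Brownian scaling, $X_n/\sqrt n=B_{T_n}/\sqrt n$
converges in law under $\QQ$ to $\frac\pi2|\mathbf N|$, where $\mathbf N$
is a standard Gaussian vector in $\R^3$. So, for $\delta>0$,
\[
\sqrt n\,\PP(X_n>\delta\sqrt n)
=X_0\,\EE_\QQ\Bigl[\frac{\sqrt n}{X_n};\,X_n>\delta\sqrt n\Bigr]
\longrightarrow
\frac{2X_0}\pi\,\EE\Bigl[\frac1{|\mathbf N|};\,\frac\pi2|\mathbf N|>\delta\Bigr].
\]
As $\delta\to0$ the right side increases to $L$, because
$\EE|\mathbf N|^{-1}=\sqrt{2/\pi}$. This gives the lower bound in
\eqref{asym}.

For the upper bound, let $m=\lfloor(1-\varepsilon)n\rfloor$ and apply
\eqref{alive} with $D_m$ in place of $D_0$. We get
\[
\PP(X_n>0)\le\PP(X_m>\delta\sqrt m)
+\PP(X_m>0)\,\frac{C(1+\delta\sqrt m)}{\sqrt{n-m}} .
\]
Using \eqref{alive} once more, for $\varepsilon<\frac12$ we find
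\[
\limsup_{n\to\infty}\sqrt n\,\PP(X_n>0)
\le\frac{L}{\sqrt{1-\varepsilon}}+\frac{C(1+X_0)\delta}{\sqrt\varepsilon}.
\]
Letting $\delta\to0$ and then $\varepsilon\to0$ proves \eqref{asym}.

Let $U_n$ be the union of the closed dyadic intervals of length $2^{-n}$
with positive $\mu$-measure. Let $D$ be a maximal admissible dyadic
interval. By \eqref{asym}, $\sqrt n\,|U_n\cap D|\to\sqrt{8/\pi}\,\mu(D)$.
By \eqref{alive}, $\sqrt n\,|U_n\cap D|\le C(|D|+\mu(D))$ if
$|D|\ge2^{-n/2}$. The part of $U_n$ outside these longer intervals lies
within $C2^{-n/2}$ of $\partial\Omega$. Dominated convergence and
Theorem~\ref{thm:main} give
\begin{equation}\label{Un}
\lim_{n\to\infty}\sqrt n\,|U_n|=\sqrt{8/\pi}\,\mu(\Omega)
=\frac2{\sqrt{\pi\log2}}\,\cH^h(\Sigma).
\end{equation}

Since $\Sigma\subset U_n\subset\Sigma_{2^{-n}}$, we have
$|\Sigma_r|\ge|U_n|$ if $2^{-n}\le r$, and
$|\Sigma_r|\le(1+2^{n+1}r)|U_n|$ for every $n$. Use the first inequality
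with $2^{-n}$ comparable to $r$, and the second with $2^{-n}$ comparable
to $r\log(1/r)$. In both cases $n\log2\sim\log(1/r)$, so \eqref{Un} gives
the first limit.

Finally, each band contains a point of $\Sigma$ by Lemma~\ref{zeros}(i),
and $\Sigma$ is covered by the $3\cdot2^n$ bands of levels $n$ and $n+1$.
By (F1), it follows that
\[
|\Sigma_{2^{-n}/n}|-\frac6n\le|\sigma_n\cup\sigma_{n+1}|
\le|\Sigma_{2\pi2^{-n}}| .
\]
The second limit now follows from the first.
\end{proof}

\end{document}
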